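\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,url}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Rep}{\operatorname{\mathbf{Rep}}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Ker}{\operatorname{Ker}}
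\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Fr}{{\operatorname{Fr}}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\ad}{{\operatorname{ad}}}

\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Descent to $\Q$ for local systems over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tannakian categories, compatible systems, Galois descent}
\subjclass[2020]{14F20, 14F30, 18M25, 11R34}

\begin{abstract}
Drinfeld showed that the pro-semisimple completion of the fundamental group of a smooth variety over a finite field is independent of $\ell$ over $\Qb$, up to inner automorphisms. He predicted that it comes from a gerbe over $\Q$. We construct such a gerbe. Its category of representations gives back the $\ell$-adic local systems for all $\ell\ne p$; on a curve, it can be chosen to give back the overconvergent $F$-isocrystals as well. We also study the expected reciprocity law for the endomorphism algebras of companions. We prove it up to sign in general, and exactly under a local parity condition which covers all cuspidal representations with a square-integrable component.
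\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected variety over $\F_p$, with fundamental group $\Pi$. For a prime $\ell\ne p$, let $\sT_\ell$ be the category of semisimple lisse $\Q_\ell$-sheaves on $X$ whose irreducible constituents over $\Qb_\ell$ have determinants of finite order. If $X$ is a curve, define $\sT_p$ in the same way with overconvergent $F$-isocrystals; we use the absolute Frobenius, so $\sT_p$ is $\Q_p$-linear. By Drinfeld \cite{dr}, all these categories are described over an algebraically closed field by a single pro-semisimple $\Qb$-group $G$. Let $\sT_\infty$ be the category of real representations of a maximal compact subgroup of $G(\C)$. This paper is about the following descent theorem.

\begin{Thm}\label{T1}
Let $v_0$ be a place of $\Q$; if $\dim X>1$, take $v_0=p$. There exist a semisimple Tannakian category $\sT$ over $\Q$ and $\otimes$-equivalences
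\[\sT\otimes\Q_v\simeq \sT_v\qquad\text{for all } v\ne v_0\]
with the following properties.
\begin{enumerate}
\item $\sT$ contains $\Rep_\Q(\Pi)$ as a full $\otimes$-subcategory, compatibly with these equivalences.
\item For $M\in\sT$ and a closed point $x\in X$, the characteristic polynomial of Frobenius at $x$ on the image of $M$ in $\sT_v$ lies in $\Q[T]$, and is the same for all finite $v\neq v_0$.
\end{enumerate}
\end{Thm}

For $v_0=p$ we get a polarisable category with all the $\ell$-adic realisations. For a curve and $v_0=\infty$, we get a category with the expected realisation at every prime, $p$ included. The condition on determinants can be relaxed to one on Weil numbers (Corollary \ref{c:mot}).

The existence of a gerbe over $\Q$ underlying $G$, with a morphism to the classifying stack of $\Pi$, is predicted in \cite[Rem. 1.4.3]{dr} on motivic grounds. Theorem \ref{T1} proves it, and no motives or algebraic cycles are needed. Here is the idea. Drinfeld's theorem lets $\Gal(\Qb/\Q)$ act on $\Rep(G)$ only up to isomorphism. The obstruction to making this action coherent lies in an $H^3$ with finite coefficients, one group of factors of $G$ at a time. Such a class is detected over $\R$, where the compact form kills it. The resulting descent is then corrected by Poitou--Tate duality. For this one must know that no correction is needed at almost all primes, which is the main point (Proposition \ref{p:aa}).

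Can the place $v_0$ be avoided? Let $X$ be a curve, and let $V$ be an irreducible representation of $G$. This is the same as a compatible system of irreducible objects with determinants of finite order. Let $E$ be the field of its Frobenius traces. Each place $w$ of $E$ gives a division algebra over $E_w$, the obstruction to realising $V$ over $E_w$; let $i_w(V)\in\Q/\Z$ be its invariant (\S\ref{s:inv}). A category with the right completions at \emph{all} places, as in the conjectural picture of \cite[App. E]{dr}, would force the reciprocity law
\[\delta(V):=\sum_w i_w(V)=0.\]

\begin{Thm}\label{T2}
a) Almost all $i_w(V)$ vanish, and $2\delta(V)=0$. If $V$ is not self-dual, then $\delta(V)=0$.\\
b) Let $x$ be a point of the smooth compactification of $X$. Suppose that the Frobenius-semisimplified Weil--Deligne representation of $V$ at $x$ has an indecomposable summand which occurs with odd multiplicity and whose field of definition has odd degree over $E$. Then $\delta(V)=0$.
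\end{Thm}

Part b) applies when the local representation at $x$ is indecomposable, that is, when the cuspidal representation attached to $V$ is square-integrable at $x$. It applies when inertia acts at $x$ through transvections in a single direction. It also applies to self-dual $V$ of odd rank, since $1$ or $-1$ is then a Frobenius eigenvalue of odd multiplicity at any point of $X$.

Two things are not proven here. I cannot show that $\delta(V)=0$ for every self-dual $V$, for instance for all $V$ of rank $2$ on a projective curve. Nor is $\sT$ canonical, as hoped for in \cite[Rem. 1.4.4]{dr}. For a curve and $v_0=\infty$, however, our category becomes independent of all choices, up to equivalence, over any totally imaginary number field (Proposition \ref{p:un}).

The closest earlier results are the following. Over a finite field, Langlands and Rapoport \cite{lr} built the expected gerbe by class field theory; see also \cite{mi}. There the band is commutative. Chin \cite{chin} proved that the neutral components of monodromy groups are independent of $\ell$ after a finite extension of coefficients, and D'Addezio \cite{da} included isocrystals. Drinfeld's theorem, which rests on \cite{laf} and \cite{abe}, treats the whole group over $\Qb$. Hui \cite{hui} used local-global principles in Galois cohomology to find a common form, over the field of coefficients, of the connected monodromy groups of a given compatible system. Theorem \ref{T1} descends the category itself, with its Artin objects, and can include the prime $p$. Brauer obstructions for companions also appear in \cite{kr}. Theorem \ref{T2} a) is the easy part of the reciprocity law and may be known to experts.

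\subsection*{Structure of the paper} Part 1 proves Theorem \ref{T1}. Section \ref{s:G} recalls Drinfeld's group and cuts it into blocks. Section \ref{s:desc} translates descent into $2$-cocycles with values in finite abelian groups, Section \ref{s:aa} deals with almost all primes, and Section \ref{s:main} concludes. Part 2 gives the extension to Weil numbers (\S\ref{s:mot}) and proves Theorem \ref{T2} (\S\ref{s:rec}). The appendix contains a lemma on Lie algebras.

\subsection*{Terminology} Semisimple groups need not be connected. Representations are finite-dimensional, and those in $\Rep_k(\Pi)$ have open kernel; they are the \emph{Artin objects}. If $\sC$ is $k$-linear, $\sC\otimes k'$ is obtained by extending scalars on morphisms and splitting idempotents. Cochains are continuous and normalised. We write $\Gamma_k$ for the absolute Galois group of $k$, $\Gamma=\Gamma_\Q$ and $\Gamma_v=\Gamma_{\Q_v}$, and we fix embeddings $\Qb\subset\Qb_v$. Finally, $\sP$ is the set of primes $\ne p$, to which we add $p$ if $\dim X=1$.

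\part{Descent}

\section{Drinfeld's group}\label{s:G}

\subsection{The set-up} For a pro-reductive group $H$, let $[H]$ be its affine quotient by the conjugation action of $H^\circ$. Let $\Pi_\Fr\subset \Pi$ be the dense subset formed by the Frobenius elements and their positive powers. Drinfeld constructs a pro-semisimple $\Qb$-group $G$ with $\pi_0(G)=\Pi$, and a map $\phi:\Pi_\Fr\to[G](\Qb)$ over $\Pi$ with Zariski dense image. We use the following facts.

\begin{enumerate}
\item[(D1)] $G^\circ$ is a product of simply connected almost simple groups $G_\alpha$ \cite[\S 3]{dr}.
\item[(D2)] For $\ell\in\sP$ and any embedding $\Qb\to\Qb_\ell$, the group $G_{\Qb_\ell}$ is isomorphic over $\Pi$ to the Tannakian group of $\sT_\ell\otimes\Qb_\ell$, in such a way that $\phi$ gives the classes of the Frobenius elements \cite[Th. 1.4.1, \S 1.5 and \S 7]{dr}.
\item[(D3)] For each $s\in\Gamma$, some $s$-semilinear automorphism of $G$ fixes the image of $\phi$ pointwise \cite[\S 1.4.2]{dr}.
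\item[(D4)] Let $H$ be a pro-semisimple group over an algebraically closed field of characteristic $0$, with $H^\circ$ a product of almost simple groups. An automorphism of $H$ which is the identity on $[H]$ is the conjugation by a point of $H^\circ$ \cite[\S 2]{dr}.
\end{enumerate}

For an open subgroup $U\subset\Pi$, let $G_U$ be its inverse image in $G$. An irreducible representation of $G_U$ defines a compatible system of irreducible sheaves, with determinants of finite order, on the covering of $X$ given by $U$. Such a system has two further properties.

\begin{enumerate}
\item[(L)] Its Frobenius eigenvalues are algebraic, are units outside $p$, and have all their complex absolute values equal to $1$. Its Frobenius traces generate a number field \cite[VII.6--7]{laf}, \cite{de12}.
\item[(R)] Its reduction modulo $\lambda$ is absolutely irreducible for almost all $\lambda$ \cite[\S 6.3]{bgp}.
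\end{enumerate}

\subsection{Blocks} Let $\Omega\supset\Qb$ be an algebraically closed field. Let $H$ be the quotient of $G$ by a normal subgroup which is a product of some of the $G_\alpha$.

\begin{defn} A semilinear automorphism of $H_\Omega$ is \emph{admissible} if it fixes the image of $\Pi_\Fr$ in $[H](\Omega)$ pointwise.
\end{defn}

By density, an admissible automorphism is the identity on $\Pi$. By density and (D4), two admissible automorphisms above the same automorphism $s$ of $\Omega$ differ by $\Int(g)$ for some $g\in H^\circ(\Omega)$. Twisting a representation by such an automorphism applies $s$ to its Frobenius traces. In particular, (D3) defines an action of $\Gamma$ on the set of factors $G_\alpha$, which commutes with that of $\Pi$.

\begin{lemma} The orbits of $\Gamma\times\Pi$ on this set are finite.
\end{lemma}

\begin{proof} The stabiliser $U$ of $\alpha$ in $\Pi$ is open, and $\Lie G_\alpha$ is an irreducible representation of $G_U$. By (L), its Frobenius traces are fixed by an open subgroup of $\Gamma$. For $s$ in this subgroup, $\Lie G_{s\alpha}$ and $\Lie G_\alpha$ are isomorphic representations of $G_U$. Hence $s\alpha=\alpha$.
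\end{proof}

A \emph{block} is the quotient of $G$ by the product of all factors outside one orbit. Thus $G$ is the fibre product of its blocks over $\Pi$. Each block is an extension of $\Pi$ by a simply connected algebraic group, and inherits the automorphisms of (D3).

\subsection{A cocycle}\label{s:coc} Let $H$ be a block. Fix a pinning of $H^\circ$, and let $N\subset H(\Qb)$ be its stabiliser. Let $C$ be the centre of $H^\circ(\Qb)$, and put
\[Z=C^\Pi.\]
The finite group $Z$ consists of those $c\in C$ for which $\Int(c)$ is trivial on $H$. The profinite group $N$ is an extension of $\Pi$ by $C$, and $H=(H^\circ\rtimes N)/C$.

This description has two consequences. First, dividing by a small open normal subgroup of $N$, we may write $H=H'\times_{\Pi'}\Pi$ with $H'$ algebraic and $\Pi'=\pi_0(H')$. Second, $H$ has a \emph{standard model} over any number field containing the $|C|$-th roots of unity: in this model, $H^\circ$ is the pinned Chevalley group and $N$ is constant.

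\begin{lemma}\label{l:a} There are such a number field $k_H$ and a family $(a_s)_{s\in\Gamma}$ of admissible $s$-semilinear automorphisms of $H$ preserving the pinning, with the following property. For $t\in\Gamma_{k_H}$, $a_t$ is the Galois action of the standard model, and $a_{st}=a_sa_t$ for all $s\in\Gamma$.
\end{lemma}

\begin{proof} We first show that the Frobenius classes in $[H']$ are all rational over one number field. Let $\gamma\in\Pi'$, and let $f$ be a function on the component $H'_\gamma$ which is invariant under $H^\circ$. If $g,h\in H'_\gamma$, then $ghg^{-1}$ is the conjugate of $h$ by $gh^{-1}\in H^\circ$. So the extension of $f$ by zero is a class function on the inverse image of $\langle\gamma\rangle$ in $H'$. It is therefore a finite linear combination of irreducible characters of this group. By (L), its values on Frobenius classes lie in a number field. The claim follows, since $\sO([H'])$ is finitely generated.

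For $k_H$ large, the Galois action of the standard model is therefore admissible. Choose representatives $s_i$ of $\Gamma/\Gamma_{k_H}$, including $1$, and take $a_1=1$. For $s_i\neq 1$, choose $a_{s_i}$ by (D3), and compose it with an inner automorphism so that it preserves the pinning. Then put $a_{s_it}=a_{s_i}a_t$.
\end{proof}

For every $f\in\sO(H)$, the map $s\mapsto a_s(f)$ is locally constant. The automorphisms $a_sa_t$ and $a_{st}$ are both admissible and pinned. Hence
\begin{equation}\label{e:zbar}
a_sa_t=\Int(\bar z_{s,t})\,a_{st}
\end{equation}
for a unique $\bar z_{s,t}\in C/Z$. In particular, the $a_s$ make $C$ and $Z$ into finite $\Gamma$-modules. Associativity shows that $\bar z$ is a $2$-cocycle. It is continuous, because the finite group $C/Z$ acts faithfully on $\sO(H)$.

\section{Descent data}\label{s:desc}

\subsection{Structures} Let $k$ be a field of characteristic $0$, with an embedding $\Qb\subset\bar k$. For $s\in\Gamma_k$, we still write $a_s$ for the $s$-semilinear automorphism of $H_{\bar k}$ which extends $a_{s|\Qb}$.

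\begin{defn} A \emph{$k$-structure} on a block $H$ is a $2$-cocycle $z:\Gamma_k^2\to C$ lifting $\bar z$. Two structures are \emph{equivalent} if they differ by the coboundary of a cochain with values in $Z$. We write $S_H(k)$ for the set of equivalence classes. A $k$-structure on $G$ is a family of $k$-structures on its blocks.
\end{defn}

\begin{lemma}\label{l:tors} The set $S_H(k)$ is nonempty if and only if the connecting map $H^2(k,C/Z)\to H^3(k,Z)$ kills $\bar z$. It is then a torsor under $H^2(k,Z)$.
\end{lemma}

\begin{proof} The coboundary of any cochain lifting $\bar z$ represents the image of $\bar z$ in $H^3(k,Z)$. Two lifts differ by a cochain with values in $Z$. Both claims follow.
\end{proof}

\subsection{The associated category} Let $z$ be a $k$-structure on $G$. Taking all blocks together, we view $a_s$ as an automorphism of $G_{\bar k}$ and $z_{s,t}$ as a point of $G^\circ$.

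A \emph{descent datum} on a representation $M$ of $G_{\bar k}$ is a family of $s$-semilinear bijections $b_s:M\to M$, for $s\in\Gamma_k$, such that
\begin{equation}\label{e:dd}
b_s\circ g=a_s(g)\circ b_s\quad(g\in G(\bar k)),\qquad b_sb_t=z_{s,t}\,b_{st},
\end{equation}
and such that $s\mapsto b_s(m)$ is locally constant for each $m\in M$. Representations with a descent datum form a $k$-linear rigid abelian $\otimes$-category $\sT(z)$. Taking $b_s=1\otimes s$ embeds $\Rep_k(\Pi)$ fully in $\sT(z)$. If $z'$ is the product of $z$ and the coboundary of a central cochain $u$, then $b_s\mapsto u_sb_s$ gives a $\otimes$-equivalence $\sT(z)\simeq\sT(z')$.

\begin{lemma}\label{l:cat} The category $\sT(z)$ is semisimple and Tannakian over $k$, and $\sT(z)\otimes\bar k\simeq\Rep(G_{\bar k})$. Its formation commutes with extensions of $k$.
\end{lemma}

\begin{proof} For $M,M'\in\sT(z)$, the formula $f\mapsto b'_sfb_s^{-1}$ defines a continuous semilinear action of $\Gamma_k$ on $\Hom_G(M,M')$. Indeed, $f$ commutes with $z_{s,t}$. By Hilbert's Theorem 90,
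\begin{equation}\label{e:hom}
\Hom_{\sT(z)}(M,M')\otimes_k\bar k=\Hom_G(M,M').
\end{equation}
Every epimorphism of $\sT(z)$ splits over $\bar k$, hence splits by \eqref{e:hom}. So $\sT(z)$ is semisimple. The forgetful functor is a fibre functor over $\bar k$.

A representation $V$ of $G_{\bar k}$ involves only finitely many blocks. Choose a finite extension $k_1/k$ such that, on these blocks, $z$ is trivial on $\Gamma_{k_1}^2$ and $\Gamma_{k_1}$ acts through the standard models. We may also assume that $V$ is defined over $k_1$. Then $V$ has a descent datum relative to $\Gamma_{k_1}$. The induced object $\bigoplus_{s\in\Gamma_k/\Gamma_{k_1}}{}^sV$ has one relative to $\Gamma_k$, and $V$ is a direct summand of it. With \eqref{e:hom}, this proves the equivalence over $\bar k$.

Finally, a $k$-linear functor between semisimple categories is an equivalence if it becomes one over $\bar k$. Applied over an extension $k'$ of $k$, this gives the last claim.
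\end{proof}

\subsection{Local structures}

\begin{prop}\label{p:loc} Let $v\in\sP\cup\{\infty\}$. There is a $\Q_v$-structure $z^v$ on $G$, well defined up to equivalence, with a $\otimes$-equivalence $\sT_v\simeq\sT(z^v)$. This equivalence respects Artin objects and, for finite $v$, Frobenius classes.
\end{prop}

\begin{proof} Put $k=\Q_v$. Choose a fibre functor $\omega$ of $\sT_v$ over $\bar k$ which extends the forgetful functor on Artin objects. Identify its automorphism group with $G_{\bar k}$, by (D2) if $v$ is finite. Let $\sE$ be the group of semilinear $\otimes$-automorphisms of $\omega$ which act by $1\otimes s$ on Artin objects, where $s\in\Gamma_k$. It is an extension of $\Gamma_k$ by $G^\circ(\bar k)$; see \cite{de90} and \cite[\S 2]{lr}.

\emph{Conjugation by $\sE$ is admissible.} It suffices to check this for one element above each $s$. If $v=\ell\ne p$, the Tannakian group of $\sT_\ell$ is a $\Q_\ell$-form of $G_{\bar k}$, and the Frobenius elements are rational points of this form.

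Suppose $v=p$. The class attached to a point of the universal covering can be computed on the fibre functor at this point, which is defined over $\Q_p^\nr$. If $s$ acts on $\Q_p^\nr$ as the $n$-th power of Frobenius, with $n\in\Z$, then the $n$-th power of the crystalline Frobenius gives an element of $\sE$ above $s$. This element commutes with the linearised Frobenius, so it fixes the class in question. Such $s$ are dense in $\Gamma_p$, and we conclude by continuity.

Suppose $v=\infty$. We may work with a block $H$, and then with $H'$ as in \S\ref{s:coc}. A Frobenius class is represented by a semisimple element of $H'(\C)$. By (L), this element lies in a compact subgroup. It is therefore conjugate under $H^\circ(\C)$ to an element of the chosen maximal compact subgroup. So its class is fixed by the complex conjugation of the compact form.

\emph{The cocycle.} By the above, $\sE$ preserves the blocks. It is thus the fibre product over $\Gamma_k$ of extensions $\sE_H$ of $\Gamma_k$ by $H^\circ(\bar k)$. Since $H^\circ$ is algebraic, the corresponding gerbe has a point over a finite extension of $k$. So $\sE_H$ has a continuous splitting $t\mapsto\beta_t$ over an open subgroup.

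The automorphisms $\Int(\beta_t)$ and $a_t$ agree on $\sO(\Pi)$, and $\sO(H)$ is finitely generated over $\sO(\Pi)$. They therefore agree for $t$ in a smaller open subgroup $\Gamma'$, which we take inside $\Gamma_{k_H}$. For each representative $s$ of $\Gamma_k/\Gamma'$, admissibility gives $\beta_s\in\sE_H$ above $s$ with $\Int(\beta_s)=a_s$. Put $\beta_{st}=\beta_s\beta_t$ for $t\in\Gamma'$. By \eqref{e:zbar},
\[z^v_{s,t}=\beta_s\beta_t\beta_{st}^{-1}\]
lies in $C$ and defines a $k$-structure on $H$.

The $\beta_s$ are unique up to $Z$. By (D4), the identification of the group of $\omega$ with $G_{\bar k}$ is unique up to conjugation by $G^\circ(\bar k)$. So the class of $z^v$ is well defined. The functor $M\mapsto(\omega(M),(\beta_s))$ from $\sT_v$ to $\sT(z^v)$ becomes an equivalence over $\bar k$, hence is one.
\end{proof}

\begin{cor}\label{c:ex} For any block $H$, the set $S_H(\Q)$ is nonempty. Moreover, complex conjugation acts by $-1$ on $Z^\vee=\Hom(Z,\Qb^*)$.
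\end{cor}

\begin{proof} Since $Z$ is finite, the map $H^3(\Q,Z)\to H^3(\R,Z)$ is bijective \cite[I, Th. 4.10 (c)]{adt}. As $S_H(\R)$ contains $z^\infty$, the first claim follows from Lemma \ref{l:tors}. The finite normal subgroup $Z$ lies in every maximal compact subgroup. So complex conjugation fixes $Z$ pointwise, and inverts its characters.
\end{proof}

\section{Almost all primes}\label{s:aa}

\begin{prop}\label{p:aa} Let $z$ be a $\Q$-structure on a block $H$. For almost all $\ell$, its restriction to $\Gamma_\ell$ is equivalent to $z^\ell$.
\end{prop}

\begin{proof} Let $\sH$ be the Chevalley group over $\Z$ given by the pinning of $H^\circ$, and put $\fh_\Z=\Lie\sH$. Write $\Lie H^\circ=\bigoplus_\alpha\fh_\alpha$ for the decomposition into simple factors. Let $U\subset\Pi$ be the open normal subgroup which fixes every $\alpha$. Let $I\subset\Gamma_\ell$ be the inertia group, $L=\Q_\ell^\nr$, and $R$ the ring of integers of $L$.

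Excluding finitely many primes, we assume the following:
\begin{itemize}
\item $\ell\ne p$, $I\subset\Gamma_{k_H}$, and $z$ factors through $(\Gamma_\ell/I)^2$;
\item each $\fh_\alpha$ has absolutely irreducible reduction as a representation of $U$, by (R), and Lemma \ref{l:lie} applies in its dimension;
\item over $\Z_\ell$, the isogeny $\sH\to\sH^\ad$ is finite \'etale and the adjoint representation of $\sH^\ad$ is a closed immersion.
\end{itemize}
As $R$ is strictly henselian, the last assumption has this consequence:
\begin{equation}\label{e:star}
g\in H^\circ(\Qb_\ell)\text{ and }\Ad(g)\in GL(\fh_\Z\otimes R)\ \Longrightarrow\ g\in\sH(R).
\end{equation}

The category $\sT_\ell$ gives a $\Q_\ell$-form of $H_{\Qb_\ell}$. Let $(\tau_s)_{s\in\Gamma_\ell}$ be its Galois action. Let $\rho:\Pi\to H(\Qb_\ell)$ be the monodromy representation, whose image is fixed by the $\tau_s$. We proceed in three steps.

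1) \emph{A lattice.} Since $\tau_s$ differs from $a_s$ by an inner automorphism, the $\tau_t$ for $t\in I$ preserve each $\fh_\alpha$. They define an $L$-form of it. Lemma \ref{l:lie} gives a canonical $U$-stable $R$-lattice $\Lambda_\alpha$ in this form. By uniqueness, $\Lambda=\bigoplus\Lambda_\alpha$ is stable under $\rho(\Pi)$ and under all $\tau_s$.

By the same lemma, $\Lambda$ is the Chevalley lattice of a pinning. We may change the identification (D2) by an inner automorphism so that this is our fixed pinning. Then $\Lambda=\fh_\Z\otimes R$. This lattice is also stable under $N$ and under all $a_s$, which preserve the pinning.

2) \emph{We have $\tau_t=a_t$ for $t\in I$.} Both automorphisms are $t$-semilinear and fix $\fh_\Z$ pointwise, so they agree on $H^\circ$. In particular, they fix $\sH(R)$ pointwise. Now let $n\in N$ have image $\gamma\in\Pi$, and write $n=g\rho(\gamma)$ with $g\in H^\circ(\Qb_\ell)$. Then $\Ad(g)$ preserves $\Lambda$, so $g\in\sH(R)$ by \eqref{e:star}. Hence $\tau_t(n)=n=a_t(n)$. As $H^\circ$ and $N$ generate $H$, the claim follows.

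3) \emph{The cocycle is unramified.} For $s\in\Gamma_\ell$, write $a_s=\Int(g_s)\tau_s$ with $g_s\in H^\circ(\Qb_\ell)$. Again $\Ad(g_s)$ preserves $\Lambda$, so $g_s\in\sH(R)$. The elements $t\in\Gamma_\ell\cap\Gamma_{k_H}$ such that $a_t=\tau_t$ form an open subgroup, which contains $I$ by 2). By Lemma \ref{l:a}, we may choose $g_s$ constant on its left cosets, with $g_1=1$. Taking $\beta_s=g_s\tau_s$ in the proof of Proposition \ref{p:loc}, we find
\[z^\ell_{s,t}=g_s\,\tau_s(g_t)\,g_{st}^{-1}.\]
Since $I$ is normal and fixes every $g_t$, this depends only on the classes of $s$ and $t$ modulo $I$.

Thus $z^\ell/z$ is a $2$-cocycle of $\Gamma_\ell/I\simeq\hat\Z$ with values in the finite module $Z$. It is a coboundary, because $H^2(\hat\Z,Z)=0$.
\end{proof}

\section{Main result}\label{s:main}

\subsection{Proof of Theorem \ref{T1}} Let $H$ be a block. Choose $z\in S_H(\Q)$ by Corollary \ref{c:ex}. For $v\ne v_0$, let $c_v\in H^2(\Q_v,Z)$ be the class which carries the restriction of $z$ to $z^v$. By Proposition \ref{p:aa}, almost all $c_v$ are zero. Consider the Poitou--Tate exact sequence \cite[I, Th. 4.10 (b)]{adt}
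\begin{equation}\label{e:pt}
H^2(\Q,Z)\to\bigoplus_vH^2(\Q_v,Z)\to\Hom\bigl((Z^\vee)^\Gamma,\Q/\Z\bigr)\to0.
\end{equation}

The single summand $H^2(\Q_{v_0},Z)$ maps onto the last term. Indeed, if $v_0$ is finite, local duality identifies it with the dual of $(Z^\vee)^{\Gamma_{v_0}}$, a group which contains $(Z^\vee)^\Gamma$. If $v_0=\infty$, it is dual to the Tate group $\hat H^0(\R,Z^\vee)$. By Corollary \ref{c:ex}, the norm map of $\C/\R$ is zero on $Z^\vee$. So this Tate group is the $2$-torsion subgroup of $Z^\vee$, and again contains $(Z^\vee)^\Gamma$.

We may therefore choose $c_{v_0}$ so that the family $(c_v)$ comes from a class $c\in H^2(\Q,Z)$. After changing $z$ by $c$, it is equivalent to $z^v$ for all $v\ne v_0$.

Do this for every block, and let $\sT=\sT(z)$. Lemma \ref{l:cat} and Proposition \ref{p:loc} give
\[\sT\otimes\Q_v\simeq\sT(z^v)\simeq\sT_v\qquad(v\ne v_0),\]
compatibly with Artin objects. For $M\in\sT$ and a Frobenius element $\gamma$, the polynomial in (2) is the characteristic polynomial of $\phi(\gamma)$ on $M$. It does not depend on $v$. It is $\Gamma$-invariant by \eqref{e:dd}, since the $a_s$ fix $\phi(\gamma)$.\qed

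\begin{rk} The restriction $v_0=p$ in higher dimension only serves to avoid (D2) at $p$. The proof works for every $v_0$ whenever this case of (D2) is available.
\end{rk}

\subsection{Uniqueness}

\begin{prop}\label{p:un} Let $z,z'$ be two $\Q$-structures on $G$ which are equivalent at all finite places.\\
a) If they are also equivalent over $\R$, they are equivalent.\\
b) In any case, they are equivalent over every totally imaginary number field $k$. In particular, $\sT(z)\otimes k\simeq\sT(z')\otimes k$.
\end{prop}

\begin{proof} Work in a block. It suffices to show that, for any number field $k$, a locally trivial class in $H^2(k,Z)$ is zero. By \cite[I, Th. 4.10 (a)]{adt}, this is equivalent to the same statement for $H^1(k,Z^\vee)$.

The module $Z^\vee$ is the group of $\Pi$-coinvariants of $\bigoplus_\alpha C_\alpha^\vee$, where $C_\alpha$ is the centre of $G_\alpha$. As a $\Gamma_k$-module, it is thus a sum of modules induced from quotients $A$ of the $C_\alpha^\vee$. The stabiliser acts on $A$ through a subquotient $\Delta$ of the automorphism group of a connected Dynkin diagram. All Sylow subgroups of $\Delta$ are therefore cyclic.

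By Shapiro's lemma, we may replace $Z^\vee$ by $A$. By \v{C}ebotarev's theorem, a locally trivial class comes from $H^1(\Delta,A)$ and vanishes on every cyclic subgroup of $\Delta$. Hence it is zero.
\end{proof}

\part{Applications}

\section{Weakly motivic sheaves}\label{s:mot}

Following \cite[\S 1.7]{dr}, a lisse sheaf is \emph{weakly motivic} if its Frobenius eigenvalues at each closed point $x$ are $q_x$-Weil numbers, where $q_x$ is the order of the residue field. This includes the sheaves $R^if_*\Q_\ell$ for $f$ smooth and proper.

\begin{cor}\label{c:mot} There is a semisimple Tannakian category $\mathcal M$ over $\Q$ such that, for every $\ell\ne p$, $\mathcal M\otimes\Q_\ell$ is $\otimes$-equivalent to the category of semisimple weakly motivic $\Q_\ell$-sheaves on $X$. Property (2) of Theorem \ref{T1} holds for these equivalences.
\end{cor}

\begin{proof} Let $P$ be the $\Q$-group of multiplicative type whose characters are the $p$-Weil numbers. The roots of unity give a morphism $P\to\hat\Z$, and the degree gives $\Pi\to\hat\Z$. The monodromy representation and the characters $\alpha^{\deg}$ define a homomorphism from $\Pi$ to $(G\times_{\hat\Z}P)(\Qb_\ell)$.

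Its image is Zariski dense. Indeed, the closure maps onto $G$, so its derived group contains $G^\circ$. Its image in $P$ contains $P^\circ$, because $\alpha^{\deg}$ has infinite order unless $\alpha$ is a root of unity. By (L) and \cite[1.3.4]{de80}, the irreducible weakly motivic sheaves are the sheaves $V\otimes\alpha^{\deg}$, where $V$ is an irreducible representation of $G$ and $\alpha$ is a $p$-Weil number. So $G\times_{\hat\Z}P$ is the Tannakian group of the category under consideration over $\Qb_\ell$; compare \cite[\S 6]{dr}.

Take the structure $z$ constructed in \S\ref{s:main} for $v_0=p$. Let $\Gamma$ act on $P$ through its $\Q$-structure, and define $\mathcal M$ by \eqref{e:dd} for the group $G\times_{\hat\Z}P$. The points $z_{s,t}$ and $g_s$ lie in $G^\circ$, so Lemma \ref{l:cat} and Proposition \ref{p:loc} apply without change.
\end{proof}

\section{The reciprocity law}\label{s:rec}

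In this section, $X$ is a curve.

\subsection{Local invariants}\label{s:inv} Let $k$ be a field of characteristic $0$. Let $\sC$ be a $k$-linear abelian category with objects of finite length and finite-dimensional Hom spaces. Let $V$ be a simple object of $\sC\otimes\bar k$ whose isomorphism class is fixed by $\Gamma_k$. There is a unique simple object $M\in\sC$ which becomes a power $V^d$ over $\bar k$. Its endomorphism ring is a central division $k$-algebra of degree $d$. We write $[V]$ for its Brauer class.

\begin{lemma}\label{l:mult} Let $\Phi:\sC\to\sC'$ be a $k$-linear functor between two such categories. Let $V$ and $\tau$ be objects as above for $\sC$ and $\sC'$. If $\tau$ has multiplicity $\mu$ in $\Phi(V)$, then $\mu([V]-[\tau])=0$.
\end{lemma}

\begin{proof} Let $M$ and $T$ be the simple objects attached to $V$ and $\tau$. Let $D$ and $D'$ be their endomorphism algebras, of degrees $d$ and $d'$. Let $\operatorname{gr}$ refer to the socle filtration. Then $\Hom(T,\operatorname{gr}\Phi(M))$ is a module of $k$-dimension $dd'\mu$ over $D\otimes D'^{\,\mathrm{op}}$, which has degree $dd'$. So the index of this algebra divides $\mu$.
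\end{proof}

Now let $V$ be an irreducible representation of $G$, with trace field $E$. Let $w$ be a place of $E$ above $v$, induced by $\iota:\Qb\to\Qb_v$. We get a simple object $V_\iota$ of $\sT_v\otimes\Qb_v$, whose isomorphism class is defined over $E_w$. Applying the above to $\sT_v\otimes E_w$, we put
\[i_w(V)=\inv_w[V_\iota].\]

By (L), the complex conjugate of any $V_\iota$ with $v=\infty$ is its dual. So $E$ is totally real if $V$ is self-dual, and has no real place otherwise. In the first case, put $\epsilon=1$ if $V$ is orthogonal and $\epsilon=-1$ if it is symplectic. By the Frobenius--Schur theorem, at every real place $w$,
\begin{equation}\label{e:fs}
i_w(V)=0\ \text{ if }\epsilon=1,\qquad i_w(V)=\tfrac12\ \text{ if }\epsilon=-1.
\end{equation}

\subsection{Proof of Theorem \ref{T2} a)} Take $\sT$ as in Theorem \ref{T1} with $v_0=\infty$. Viewed over $\sT\otimes E$, the object $V$ has a class $[V]\in\operatorname{Br}(E)$. Its invariant at each finite place $w$ is $i_w(V)$. So almost all $i_w(V)$ vanish, and the reciprocity law for $\operatorname{Br}(E)$ gives
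\[\delta(V)=\sum_{w\text{ real}}\bigl(i_w(V)-\inv_w[V]\bigr).\]
This sum is killed by $2$. It is empty if $V$ is not self-dual.\qed

\subsection{Local monodromy} Let $F$ be the local field of the curve at $x$, and $W_F$ its Weil group. Normalise $\deg:W_F\to\Z$ so that a geometric Frobenius has degree $[k(x):\F_p]$.

For $\ell\ne p$, let $\sB_\ell$ be the category of smooth representations of $W_F$ over $\Q_\ell$. Let $\sB_p$ be the category of finite-dimensional $\Q_p^\nr$-vector spaces with a bijective semilinear Frobenius and a commuting smooth semilinear action of $\Gamma_F$. For each finite $v$, the category $\sB_v$ is $\Q_v$-linear. Moreover, $\sB_v\otimes\Qb_v$ is the category of smooth representations of $W_F$ over $\Qb_v$; for $v=p$, this is Fontaine's linearisation.

The local monodromy theorems attach to an object of $\sT_v$ an object of $\sB_v$ with a nilpotent operator $\mathsf N$, in a $\Q_v$-linear way. See \cite[\S 8]{de73} and, for $v=p$, \cite[\S 3]{mar}. For $m\ge1$, we obtain a $\Q_v$-linear functor
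\[P_m=\frac{\Ker \mathsf N\cap\IM \mathsf N^{m-1}}{\Ker \mathsf N\cap\IM \mathsf N^m}:\sT_v\to\sB_v.\]

The indecomposable summands of length $m$ in Theorem \ref{T2} b) correspond to the irreducible constituents of $P_m(V)$, with the same multiplicities and fields of definition. We use two known facts.
\begin{itemize}
\item $P_m(V)$ is pure of weight $1-m$ \cite[1.8.4]{de80}.
\item There is an $E$-valued character of $W_F$ whose image under each $\iota:\Qb\to\Qb_v$, for $v$ finite, is the character of $P_m(V_\iota)$. This is \cite[Th. 9.8]{de73}, extended to $v=p$ in \cite{cl}.
\end{itemize}

\subsection{The law for the Weil group}

\begin{lemma}\label{l:weil} Let $j\in\{0,1\}$ and $\epsilon=\pm1$. Let $\tau$ be an irreducible smooth representation of $W_F$ over $\Qb$, whose character takes its values in a totally real number field $E'$. Suppose that there is a nondegenerate equivariant pairing $\tau\otimes\tau\to\Qb(-j)$ of symmetry sign $(-1)^j\epsilon$. Define $i_w(\tau)$ using $\sB_v$ at the finite places $w$ of $E'$, and by the rule \eqref{e:fs} at the real places. Then $\sum_wi_w(\tau)=0$.
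\end{lemma}

\begin{proof} We exhibit a central simple $E'$-algebra with these invariants.

If $j=0$, put $Q=\Q$ and $\pi=1$, and let $h_v$ be the unit object of $\sB_v$. If $j=1$, choose an elliptic curve over $\F_p$ whose Frobenius $\pi$ satisfies $\pi^2=-p$. Let $h_v\in\sB_v$ be its first \'etale or crystalline cohomology group. Let $Q$ be the opposite of its algebra of endomorphisms over $\F_{p^2}$; this is a definite quaternion algebra. In both cases, the Weil representation of $h_v$ is the standard module of $Q\otimes\Qb_v$, on which $g$ acts by $\pi^{\deg g}$.

Since $\tau$ is irreducible, an open subgroup of finite index of $W_F$ acts on it through an unramified character. By the pairing, the square of this character is $p^{j\deg}$. So we may choose a finite Galois extension $F'/F$, with residue field containing $\F_{p^2}$, such that $W_{F'}$ acts on $\tau$ by $(-p)^{j\deg/2}$. Put $\Delta=\Gal(F'/F)$ and
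\[Y_v=h_v\otimes\Q[\Delta],\qquad \sA=Q\otimes\End_\Q(\Q[\Delta]).\]
Define $r:W_F\to\sA^*$ by $r(g)=\pi^{\deg g}\otimes g$. The Weil representation of $Y_v$ is the standard module of $\sA\otimes\Qb_v$, with $W_F$ acting through $r$. It contains every conjugate of $\tau$, by Frobenius reciprocity.

Let $B\subset\sA$ be the centraliser of $r(W_F)$. It is semisimple, because $r(W_F)$ is finite modulo scalars. The algebra $\sA$ acts on the restriction of $Y_v$ to $F'$, so $B$ acts on $Y_v$. The map $B\otimes\Q_v\to\End(Y_v)$ is bijective, as one sees over $\Qb_v$. Let $B_\tau$ be the simple factor of $B\otimes E'$ corresponding to $\tau$. It is central over $E'$, and its invariant at a finite place $w$ is $i_w(\tau)$.

Let $w$ be a real place, and let $Y$ be the standard module of $\sA\otimes\C$. The algebra $\sA\otimes\R$ is the commutant of an antilinear operator $J$ on $Y$ with $J^2=(-1)^j$. Multiply $r$ and $\tau$ by the real character $p^{-j\deg/2}$. They then have finite image, and $\tau$ becomes a self-dual representation $\tau'$ of sign $(-1)^j\epsilon$. So $\tau'$ carries an equivariant antilinear operator $J'$ with $J'^2=(-1)^j\epsilon$.

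The $\tau'$-isotypic part of $Y$ is stable under $J$; write it as $\tau'\otimes W$. On it we have $J=J'\otimes J''$, where $J''$ is antilinear and $J''^2=\epsilon$. The algebra $B_\tau\otimes_{E'}\R$ is the commutant of $J''$ in $\End(W)$. Its invariant is therefore given by \eqref{e:fs}. The lemma now follows from the reciprocity law for $B_\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{T2} b)} By a), we may assume that $V$ is self-dual, of sign $\epsilon$; then $E$ is totally real. Choose $m$ such that $P_m(V)$ has an irreducible constituent with odd multiplicity $\mu$, whose character generates an extension $E'/E$ of odd degree.

Let $j\in\{0,1\}$ be congruent to $m-1$ modulo $2$. Let $\Phi$ be the Tate twist of $P_m$ such that $\Phi(V)$ has weight $j$, and let $\tau$ be the corresponding constituent of $\Phi(V)$. By purity, the complex conjugate of $\tau$ under any embedding is $\tau^\vee(-j)$. Since $E'$ has a real place, $\tau\simeq\tau^\vee(-j)$. It follows that $E'$ is totally real.

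Let $\langle\ ,\ \rangle$ be the pairing on $V$. The formula
\[(\mathsf N^{m-1}y,\ \mathsf N^{m-1}y')\longmapsto\langle y,\ \mathsf N^{m-1}y'\rangle\]
defines a nondegenerate equivariant pairing on $\Phi(V)$, with values in $\Qb_\ell(-j)$ and of sign $(-1)^{m-1}\epsilon=(-1)^j\epsilon$. The semisimplification of $\Phi(V)$ inherits a pairing of the same sign. A self-dual constituent of the opposite sign would have even multiplicity. So the pairing on $\tau$ has sign $(-1)^j\epsilon$, and Lemma \ref{l:weil} applies to $\tau$.

Let $w'$ be a place of $E'$ above a place $w$ of $E$. We claim that
\[\mu\,[E'_{w'}:E_w]\,i_w(V)=\mu\, i_{w'}(\tau).\]
If $w'$ is finite, this is Lemma \ref{l:mult} for $\Phi$ over $E'_{w'}$. If $w'$ is real, it follows from \eqref{e:fs}. Summing over $w'$ and using Lemma \ref{l:weil}, we get
\[\mu\,[E':E]\,\delta(V)=0.\]
The coefficient is odd, and $2\delta(V)=0$ by a). Hence $\delta(V)=0$.\qed

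\appendix
\section{Lattices in Lie algebras}

Stronger integrality results for monodromy groups are proven in \cite{bgp}. The following elementary statement is enough for Section \ref{s:aa}.

\begin{lemma}\label{l:lie} Fix $n\ge1$. The following holds for all primes $\ell$ large enough with respect to $n$. Let $L=\Q_\ell^\nr$, with ring of integers $R$. Let $\fg$ be a noncommutative Lie algebra of dimension $n$ over $L$. Let $U$ be a group of automorphisms of $\fg$ which preserves an $R$-lattice with irreducible reduction. Then there is a unique $U$-stable lattice $\Lambda$ such that
\[[\Lambda,\Lambda]\subset\Lambda,\qquad[\Lambda,\Lambda]\not\subset\ell\Lambda.\]
Moreover, $\Lambda$ is isomorphic to the Lie algebra of a simply connected Chevalley group over $R$.
\end{lemma}

\begin{proof} By irreducibility and Nakayama's lemma, the $U$-stable lattices differ from one another by powers of $\ell$. Multiplying a lattice by $\ell$ multiplies its structure constants by $\ell$. This proves the existence and uniqueness of $\Lambda$.

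The derived algebra of $\Lambda/\ell\Lambda$ is nonzero and $U$-stable, so $\Lambda/\ell\Lambda$ is perfect. The radical of its Killing form is also $U$-stable, so this form is either zero or nondegenerate. Now the perfect Lie brackets on $\Z^n$ with zero Killing form make up a scheme of finite type over $\Z$. Its generic fibre is empty by Cartan's criterion. For large $\ell$, the Killing form of $\Lambda$ is therefore unimodular.

Let $\mathcal L$ be the $\Z$-scheme of Lie brackets on $\Z^n$ with invertible Killing form. Consider the finitely many simply connected Chevalley groups of dimension $n$, and choose bases of their Lie algebras. After inverting an integer, they define orbit maps $GL_n\to\mathcal L$. Over $\Q$, these maps are jointly surjective, by the classification of semisimple Lie algebras. They are also smooth over $\Q$, because $H^2(\mathfrak s,\mathfrak s)=0$ for $\mathfrak s$ semisimple. Both properties hold after inverting a larger integer, depending only on $n$. Since $R$ is strictly henselian, the $R$-point of $\mathcal L$ given by a basis of $\Lambda$ lifts along one of these maps. This gives the required isomorphism.
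\end{proof}

\end{document}
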